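# A quasi-polynomial approximation scheme for pattern maximum likelihood

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pattern (or profile) maximum likelihood distribution maximizes the probability of the unlabelled histogram of $n$ samples. The best previous worst-case guarantee for an efficient algorithm was a fraction $\exp(-O(\sqrt n\log n))$ of the optimal likelihood. We give a deterministic algorithm that attains a fraction $1-\varepsilon$ in time $\exp(\operatorname{polylog}(n/\varepsilon))$. The main tool is a new correlation-decay theorem for permanents of totally positive band matrices with repeated rows. We also improve the polynomial-time guarantee to $\exp(-O(n^{1/3}\log^{4/3}n))$, using randomization.

## 1. Introduction

Suppose a sample of size $n\ge2$ contains $m$ distinct symbols, with multiplicities $\mu_1,\dots,\mu_m$. Its *pattern* records which observations are equal. Under a discrete distribution $p$, this pattern has probability
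$$P(p)=\sum_{\varphi\text{ injective}}\ \prod_{j=1}^m p_{\varphi(j)}^{\mu_j}.$$
For $m\le k\le\infty$, let $\mathrm{OPT}_k$ be the supremum of $P(p)$ over distributions with at most $k$ atoms. A maximizer is a *pattern maximum likelihood* (PML) distribution [13]. Profile maximum likelihood is the same problem, since its objective is a constant multiple of $P$. We measure running time in terms of the sample length $n$.

PML is a single estimator that has optimal sample complexity, over a wide range of accuracies, for entropy, support size, the sorted distribution and other symmetric properties [1, 12]. Computing it is the difficulty. The objective is a permanent, and the optimization is not convex. Chan, Fernandes, Kashyap and Krishnapur [6] note that the problem "appears to be computationally hard". They study when the uniform distribution is a local optimum, both for PML and for its Bethe approximation.

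### Previous results

Exact solutions are known for short or special patterns [2]. Heuristics include the Bethe approximation of Vontobel [16] and the dynamic program of Pavlichin, Jiao and Weissman [14]. The provable polynomial-time guarantees are as follows.

| Authors | Fraction of the optimum attained |
|---|---|
| Charikar, Shiragur, Sidford [8] | $\exp(-O(n^{2/3}\log^3 n))$ |
| Anari, Charikar, Shiragur, Sidford [3] | $\exp(-O(\sqrt n\log n))$ |
| Anari, Charikar, Shiragur, Sidford [4] | $\exp(-O(D\log n))$ |

Here $D$ is the number of distinct multiplicities, which can be of order $\sqrt n$.

Charikar, Jiang, Shiragur and Sidford [7] obtain a factor $\exp(-\tilde O(n^{1/3}))$ against a weaker benchmark, the best distribution on a coarse grid. This suffices for their statistical applications. To my knowledge, no constant-factor approximation was known even in time $\exp(n^{o(1)})$.

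### New results

**Theorem 1.** There is a deterministic algorithm with the following guarantee. Given a pattern of length $n$, an alphabet bound $m\le k_0\le\infty$ and $\varepsilon\in(0,\frac12]$, it outputs a rational distribution $p$ with at most $k_0$ atoms such that
$$P(p)\ge(1-\varepsilon)\,\mathrm{OPT}_{k_0}.$$
It also computes $\mathrm{OPT}_{k_0}$ to relative error $\varepsilon$. Its running time is $\exp\big(O(\log^{18}(n/\varepsilon))\big)$.

In particular, approximating PML within a factor $1-1/\mathrm{poly}(n)$ is not NP-hard unless NP has quasi-polynomial-time algorithms.

**Theorem 2.** A randomized polynomial-time algorithm outputs a distribution $p$ with at most $k_0$ atoms such that, with probability at least $1-e^{-n^{1/3}}$,
$$P(p)\ge\exp\big(-O(n^{1/3}\log^{4/3}n)\big)\,\mathrm{OPT}_{k_0}.$$

Theorem 1 rests on a general result about permanents. A nonnegative matrix is *totally positive of order two* (TP2) if $A_{ij}A_{i'j'}\ge A_{ij'}A_{i'j}$ whenever $i<i'$ and $j<j'$.

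**Theorem 3.** Let $A$ be an $N\times N$ TP2 matrix with $\operatorname{per}A>0$. Suppose its rows are divided into $K$ classes of consecutive identical rows, and the nonzero entries of each column lie within $w$ consecutive classes. Draw a permutation $\sigma$ with probability proportional to $\prod_iA_{i\sigma(i)}$. If $t$ is a positive integer and
$$K\ge2+9t\,w^5(\lceil\log_2N\rceil+1),$$
then for all $f,g:[N]\to[0,1]$,
$$\big|\operatorname{Cov}\big(f(\sigma(1)),\,g(\sigma(N))\big)\big|\le e^{-t}.$$

The class sizes enter only through $\log N$, and the sizes of the entries do not enter at all. This matters because in our application a column can have polynomially many nonzero entries, while $w$ is polylogarithmic.

### Method

We show that some near-optimal distribution gives a TP2 band matrix with only polylogarithmically many distinct rows per band. By Theorem 3, its log-permanent is almost a sum of local terms. Dynamic programming then finds the global maximum of that sum.

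Several ingredients have precedents:

- Superposing two matchings is the double-dimer method.
- Cancellation by loop erasure is in the spirit of Fomin [10].
- Uncrossing is the standard use of TP2. For localization of cycles in one-dimensional random permutations, see Drogin and Hernández [9]. Our cycles cannot be expected to be short, so we localize their loop erasures.
- The sparsification combines local moment matching [11], the idea behind Timofte's degree principle [15], and Barvinok's interpolation method [5].

Apart from textbook facts, the only result we import is the following.

**Barvinok's theorem [5].** If every entry of a square complex matrix is within $0.195$ of $1$, then its permanent is nonzero.

## 2. Decay of correlations: proof of Theorem 3

Notation in this section is local to it. Make row $1$ a class by itself, and number the classes $0,1,\dots,K'$ in order, so that $K'\ge K-1$. Write $c(i)$ for the class of row $i$. If rows $i$ and $i'$ are both nonzero in some column, then $|c(i)-c(i')|\le w$.

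### 2.1 Configurations and spines

Let $\sigma,\tau$ be independent copies of the random permutation. Encode the pair as a directed graph $\omega$ on the rows. For each column $j$, draw an arc with *label* $j$ from the tail $\sigma^{-1}(j)$ to the head $\tau^{-1}(j)$. Loops are allowed.

Pairs of permutations correspond bijectively to labelled directed graphs in which every row has one incoming and one outgoing arc and every label is used once. We call these graphs *configurations*.

An arc $i\to i'$ with label $j$ has weight $A_{ij}A_{i'j}$ and *type* $(c(i),c(i'))$. Its weight depends only on its label and type, and is unchanged by reversal. The probability of $\omega$ is proportional to the product $\operatorname{wt}(\omega)$ of its arc weights. We consider only configurations of positive weight, so each arc changes the class by at most $w$.

List the cycle $C$ through row $1$, starting at row $1$. Cut this list into consecutive *blocks* $B_0,\dots,B_r$. Each block starts at the first unused row and ends at the last row of the list having the same class. This is the unique decomposition with the following property.

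> $(*)$ The first and last rows of $B_i$, which may coincide, have the same class $\gamma_i$, and no later block contains a row of class $\gamma_i$.

In particular, $B_0=(1)$, $\gamma_0=0$, and the $\gamma_i$ are distinct. Let $e_i$ be the arc from $B_i$ to $B_{i+1}$, where $B_{r+1}=B_0$. We call $e_0,\dots,e_r$ the *spine arcs*, and define the *height*
$$H(\omega)=\max_i\gamma_i.$$
Thus the spine is the loop erasure of $C$ at the level of classes.

**Lemma 4.** $\big|\operatorname{Cov}(f(\sigma(1)),g(\sigma(N)))\big|\le\frac12\Pr(H=K')$.

*Proof.* Twice the covariance is the expectation of
$$Y=\big(f(\sigma(1))-f(\tau(1))\big)\big(g(\sigma(N))-g(\tau(N))\big),$$
and $|Y|\le1$. It suffices to find a weight-preserving involution of $\{H<K'\}$ that negates $Y$.

If row $N$ is not on $C$, reverse the cycle containing it.

Otherwise, row $N$ lies in a block. It is not an end row of that block, because $c(N)=K'>H$. Write the block as
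$$b_0\xrightarrow{j_1}b_1\xrightarrow{j_2}\cdots\xrightarrow{j_{h-1}}b_{h-1}\xrightarrow{j_h}b_h,$$
and replace it by
$$b_0\xrightarrow{j_h}b_{h-1}\xrightarrow{j_{h-1}}\cdots\xrightarrow{j_2}b_1\xrightarrow{j_1}b_h.$$
Since $c(b_0)=c(b_h)$, this reverses the type of each of these labelled arcs, and so preserves the weight. By $(*)$, every block keeps its set of rows and its end rows. The map therefore preserves $H$ and is an involution.

In both cases the incoming and outgoing labels at row $N$ are exchanged, while those at row $1$ are unchanged. Hence $Y$ changes sign. ∎

### 2.2 The spine is short

Put $\ell=\lceil\log_2N\rceil$.

**Lemma 5.** For every integer $s\ge0$,
$$\Pr(H>s+\ell w)\le8w^4\,\Pr(s-w<H\le s+\ell w).$$

*Proof.* We cut a piece off the spine without decreasing the weight. Identifying that piece afterwards may require choosing among many arcs. We compensate by reattaching it in comparably many ways.

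Fix $\omega$ with $H(\omega)>s+\ell w$.

**Step 1: choosing where to cut.** For $0\le h\le\ell$, put $s_h=s+hw$. Let $e_{p_h}$ be the first spine arc whose head has class greater than $s_h$. Its type $(u_h,v_h)$ satisfies
$$s_h-w<u_h\le s_h<v_h\le s_h+w.\tag{1}$$
Consequently $p_0<p_1<\dots<p_\ell$.

Let $T_h\in[1,N]$ be the number of arcs of type $(u_h,v_h)$ in the whole configuration. There is an $h<\ell$ with
$$T_{h+1}\le2T_h,\tag{2}$$
since otherwise $T_\ell>2^\ell\ge N$. Take the least such $h$, and write
$$p=p_h,\qquad(u,v)=(u_h,v_h),\qquad(u',v')=(u_{h+1},v_{h+1}),\qquad e^*=e_{p_{h+1}}.$$
Let $q$ be the last index with $\gamma_q>s_h$. Then $p<p_{h+1}<q$.

**Step 2: uncrossing.** Write $e_p$ as $a\to b$ with label $j$, and $e_q$ as $a'\to b'$ with label $j'$. We have $c(a),c(b')\le s_h<c(a'),c(b)$, so $a<a'$ and $b'<b$. Replace these two arcs by
$$a\xrightarrow{\min(j,j')}b',\qquad a'\xrightarrow{\max(j,j')}b,$$
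and call the result $\omega_0$. Applying TP2 to the two tails and to the two heads gives $\operatorname{wt}(\omega_0)\ge\operatorname{wt}(\omega)$.

The cycle $C$ has split into two cycles,
$$C'=B_0\cdots B_p\,B_{q+1}\cdots B_r\qquad\text{and}\qquad C''=B_{p+1}\cdots B_q.$$
By $(*)$, the displayed decomposition of $C'$ is its block decomposition. Thus $u\le H(\omega_0)\le s_h$.

The arc $e^*$ lies on $C''$. Property $(*)$ for $\omega$ gives two further facts.

- **(a)** $C''$ contains no row of the classes $\gamma_0,\dots,\gamma_p$. In particular, it has no row of class $u=\gamma_p$.
- **(b)** The part of $C''$ from the head of $e^*$ to $a'$ contains no row of class $v=\gamma_{p+1}$.

Among the two deleted and two new arcs, only $e_p$ has type $(u,v)$. All four have head class at most $v<v'$. So $\omega_0$ has exactly $T_h-1$ arcs of type $(u,v)$ and exactly $T_{h+1}$ arcs of type $(u',v')$.

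**Step 3: splicing.** For each arc $y\to z$ of type $(u,v)$ in $\omega_0$, form another configuration by exchanging the heads of $y\to z$ and $a'\to b$. Each label stays with its tail. Since $c(z)=c(b)=v$, no type or weight changes.

By (a), the arc $y\to z$ is not on $C''$. The exchange therefore inserts $C''$, as a path from $b$ to $a'$, between $y$ and $z$.

The height is unchanged. This is clear if $y\to z$ is not on $C'$. If it is on $C'$, it is not a spine arc, because $v>H(\omega_0)$. It therefore lies inside a block. That block contains class $\gamma_p$, so it is one of $B_0,\dots,B_p$. By (a), inserting $C''$ into it preserves $(*)$, and the spine stays the same.

Counting $\omega_0$, we have produced $T_h$ *images* of $\omega$. Each image $\omega'$ satisfies
$$\operatorname{wt}(\omega')\ge\operatorname{wt}(\omega),\qquad s_h-w<H(\omega')\le s_h,$$
and has exactly $T_{h+1}$ arcs of type $(u',v')$.

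**Step 4: decoding.** The height of $\omega'$ determines $h$. We claim that $\omega$, and the splice used if there was one, can be recovered from $\omega'$ and the following data:

1. the classes $u,v,u',v'$, for which (1) leaves at most $w^4$ choices;
2. two bits, recording whether $j<j'$ and whether a splice was made;
3. the arc $e^*$, which is one of the arcs of type $(u',v')$ in $\omega'$.

Walk forward from $e^*$. By (b), the first arc with head class $v$ is the outgoing arc of $a'$.

If a splice was made, also walk backward from $e^*$. By (a), the first arc with tail class $u$ is $y\to b$. Exchanging the heads of the two arcs found recovers $\omega_0$ and the splice.

In $\omega_0$ we now know the arc $a'\to b$. The arc $a\to b'$ is the unique spine arc with tail class $u$. The first bit then recovers $\omega$. This proves the claim.

**Step 5: counting.** Let each $\omega$ send mass $\operatorname{wt}(\omega)/T_h$ to each of its images $\omega'$. By (2), this mass is at most $2\operatorname{wt}(\omega')/T_{h+1}$.

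Fix $\omega'$ and the data in items 1 and 2. These determine $T_{h+1}$, and item 3 leaves at most $T_{h+1}$ possible transfers to $\omega'$. Summing over the at most $4w^4$ choices of data, $\omega'$ receives at most $8w^4\operatorname{wt}(\omega')$.

Every image has height in $(s-w,\,s+\ell w]$, so the lemma follows. ∎

*Proof of Theorem 3.* Put $G(s)=\Pr(H>s)$. Applying Lemma 5 at $s+w$ and rearranging gives, for $s\ge0$,
$$G\big(s+(\ell+1)w\big)\le\frac{8w^4}{8w^4+1}\,G(s)\le e^{-1/(9w^4)}G(s).$$
Since $K'-1\ge9tw^4\cdot(\ell+1)w$, iteration gives $\Pr(H=K')=G(K'-1)\le e^{-t}$. Now apply Lemma 4. ∎

### 2.3 A form for permanents

Write $Z[i,j]$ for the permanent of the principal submatrix on the indices $i,\dots,j$. The empty permanent is $1$.

**Corollary 6.** A TP2 matrix with positive permanent has positive diagonal. Under the hypotheses of Theorem 3,
$$\left|\frac{Z[1,N]\,Z[2,N-1]}{Z[1,N-1]\,Z[2,N]}-1\right|\le N^2e^{-t}.$$

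*Proof.* By TP2, exchanging the values of a permutation $\sigma$ at $1$ and $\sigma^{-1}(1)$ does not decrease its weight. This map is $N$-to-one onto the permutations fixing $1$, so $\Pr(\sigma(1)=1)\ge1/N$. In particular $A_{11}Z[2,N]>0$, and induction proves the first statement.

Similarly, $\Pr(\sigma(N)=N)\ge1/N$. The displayed ratio equals
$$\frac{\Pr(\sigma(1)=1,\ \sigma(N)=N)}{\Pr(\sigma(1)=1)\,\Pr(\sigma(N)=N)},$$
so Theorem 3 applied to the two indicators gives the bound. ∎

## 3. Reformulating PML

**Lemma 7.** For finite $k\ge m$, we have $\mathrm{OPT}_k\ge(1-\frac{m^2}{2k})\,\mathrm{OPT}_\infty$.

*Proof.* Given $p$, map its symbols independently and uniformly into $[k]$, and let $p'$ be the image distribution. A sample with $m$ distinct symbols keeps its pattern with probability at least $1-\binom m2/k$. Hence $\mathbb E\,P(p')\ge(1-\frac{m^2}{2k})P(p)$. ∎

Some authors allow $p$ to have a continuous part. The same proof applies, sending each draw from that part to an independent uniform symbol. Thus the supremum is the same.

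Fix a finite $k\ge m$. Let $x_1\le\dots\le x_k$ be the multiplicities padded with $k-m$ zeros. Put $\kappa(\lambda,x)=e^{-\lambda}\lambda^x$, with $0^0=1$. For $\lambda\in[0,\infty)^k$, define
$$F(\lambda)=\operatorname{per}\big(\kappa(\lambda_i,x_j)\big)_{i,j\le k}.$$
If $S=\sum_i\lambda_i>0$, homogeneity gives $F(\lambda)=(k-m)!\,e^{-S}S^nP(\lambda/S)$. The factor $e^{-S}S^n$ is largest at $S=n$. Therefore $F$ attains its maximum $F^*$ at some $\lambda^*$ with $\sum_i\lambda_i^*=n$, and
$$F^*=(k-m)!\,e^{-n}n^n\,\mathrm{OPT}_k,\qquad\frac{P(\lambda/S)}{\mathrm{OPT}_k}\ge\frac{F(\lambda)}{F^*}.\tag{3}$$
It thus suffices to maximize $F$, with no constraint on $\sum_i\lambda_i$.

We use two elementary bounds:
$$\kappa(\lambda',x)\ge e^{-(\lambda'-\lambda)}\kappa(\lambda,x)\quad\text{for }\lambda'\ge\lambda,\tag{4}$$
$$\kappa(\lambda,x)\le e^{-(\sqrt\lambda-\sqrt x)^2}\kappa(x,x).\tag{5}$$
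For $\lambda,x>0$, bound (5) follows from $x\log(\lambda/x)\le2x(\sqrt{\lambda/x}-1)$. The boundary cases are immediate.

## 4. A sparse near-optimal solution

We may assume that $1/\varepsilon$ is an integer. In this section and the next, set
$$\Lambda=\log(n/\varepsilon),\qquad\delta=\varepsilon/10,\qquad k=\min(k_0,\,n^2/\delta),$$
$$R=\Big\lceil\sqrt{\log(k^2/\delta)}\Big\rceil,\qquad d=\lceil\log_3(k/\delta)\rceil,\qquad\eta=2^{-\lceil\log_2(k/\delta)\rceil}.$$
Each of $R^2$, $d$, $\log k$ and $\log(1/\eta)$ is $O(\Lambda)$. By Lemma 7, $\mathrm{OPT}_k\ge(1-\delta)\mathrm{OPT}_{k_0}$.

### 4.1 Replacing nearby rows by a few distinct rows

**Lemma 8.** Let $I,W$ be compact intervals whose lengths satisfy $|I|\,|W|\le\frac1{20}$. For every $\theta\in I^r$ there is a $\theta'\in I^r$ with at most $d+2$ distinct entries such that, simultaneously for all $y\in W^r$,
$$\operatorname{per}\big(\exp(\theta'_iy_j-e^{\theta'_i})\big)\ \ge\ e^{-r3^{-d}}\operatorname{per}\big(\exp(\theta_iy_j-e^{\theta_i})\big).$$

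*Proof.* Consider the compact set of vectors in $I^r$ that have the same first $d$ power sums as $\theta$. Let $\theta'$ minimize $\sum_ie^{\theta'_i}$ on this set.

Suppose $\theta'$ had $d+1$ distinct entries in the interior of $I$. Consider the Jacobian, in those coordinates, of the $d$ power sums together with $\sum_ie^{\theta'_i}$. Its columns are $(1,2\xi,\dots,d\xi^{d-1},e^\xi)$ at $d+1$ distinct points $\xi$. By Rolle's theorem, a nontrivial linear combination of these functions has at most $d$ zeros, so the Jacobian is nonsingular. The inverse function theorem would then let us decrease the objective while fixing the power sums, a contradiction. Allowing for the endpoints of $I$, the vector $\theta'$ has at most $d+2$ distinct entries.

Fix $\theta_0\in I$ and $y_0\in W$, and put
$$\Phi_\theta(z)=\frac1{r!}\operatorname{per}\big(e^{z(\theta_i-\theta_0)(y_j-y_0)}\big).$$
Extracting row and column factors gives
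$$\operatorname{per}\big(\exp(\theta_iy_j-e^{\theta_i})\big)=r!\,\exp\Big(y_0\sum_i\theta_i+\theta_0\sum_j(y_j-y_0)-\sum_ie^{\theta_i}\Big)\,\Phi_\theta(1).$$
The prefactor does not decrease when $\theta$ is replaced by $\theta'$. It remains to compare $\Phi_\theta(1)$ and $\Phi_{\theta'}(1)$.

For complex $|z|\le3$, all entries of the matrix defining $\Phi_\theta(z)$ are within $e^{0.15}-1<0.17$ of $1$. By Barvinok's theorem, $\Phi_\theta$ has an analytic logarithm on this disc that vanishes at $0$. Its real part is at most $0.15r$. By Carathéodory's coefficient inequality, its coefficient of $z^s$ has modulus at most $0.3\,r\,3^{-s}$. The same holds for $\theta'$.

The coefficient of $z^s$ in $\Phi_\theta$ is a symmetric polynomial in $\theta$ of degree at most $s$. It is therefore determined by the first $s$ power sums. So $\Phi_\theta$ and $\Phi_{\theta'}$ agree through order $d$, and so do their logarithms. Hence
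$$|\log\Phi_\theta(1)-\log\Phi_{\theta'}(1)|\le0.6\,r\sum_{s>d}3^{-s}\le r3^{-d}.\qquad∎$$

### 4.2 Bins, windows and levels

For each integer $0\le q\le\sqrt n$, define the *window*
$$W_q=\{x\ge0:\ q-R\le\sqrt x\le q+1+R\}.$$
This is an interval of length at most $X_q=2(2R+1)(q+R+1)$. Both of its endpoints are nondecreasing in $q$.

Cover $[\eta,n]$ by the following intervals:

- the dyadic intervals $[2^{-h},2^{1-h}]$ contained in $[\eta,1]$, each given index $q=0$;
- the intervals $[q^2,(q+1)^2]$ for $1\le q\le\sqrt n$, each given index $q$.

Cut each interval of index $q$ into $\lceil60X_q/\max(q,1)\rceil$ equal closed *bins*. These inherit the index $q$ and the window $W_q$.

An interval $[a,b]$ of index $q$ has $(b-a)/a\le3/\max(q,1)$. So, within one bin, $\log\lambda$ ranges over an interval $I$ with
$$|I|\,|W_q|\le\tfrac1{20}.\tag{6}$$

A given $x$ belongs to $W_q$ for at most $2R+2$ values of $q$, and these values are consecutive. There are $O(R+R^2/q)$ bins of index $q\ge1$, and $O(R^2\Lambda)$ bins of index $0$. Thus the bins whose windows contain $x$ are consecutive, and their number is at most
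$$B=O(\Lambda^2).\tag{7}$$

In each bin, mark $4n/\eta+1$ equally spaced points, including the endpoints. Their spacing is at most $\eta$. A *level* is a bin together with one of its marked points. Order the levels first by bin and then by value. There are $\mathrm{poly}(n/\varepsilon)$ levels, and their values are rationals with $O(\Lambda)$ bits.

Suppose each row $i\le k$ is assigned a bin, of index $q_i$, and a value $\lambda_i$ in that bin. Define
$$A_{ij}=\lambda_i^{x_j}\,\mathbf 1\{x_j\in W_{q_i}\},\qquad\tilde F=e^{-\sum_i\lambda_i}\operatorname{per}A.\tag{8}$$
We always have $\tilde F\le F(\lambda)$.

Call a nondecreasing sequence of $k$ levels *sparse* if it uses at most $d+2$ distinct levels from each bin.

**Proposition 9.** Some sparse sequence has $\tilde F\ge(1-4\delta)F^*$.

*Proof.* Start from the maximizer $\lambda^*$ and make four changes.

*Truncate.* Consider the terms of $F(\lambda^*)$ that match row $i$ to column $j$. By (5), their sum is at most $e^{-(\sqrt{\lambda^*_i}-\sqrt{x_j})^2}F(\lambda')$, where $\lambda'$ is $\lambda^*$ with its $i$th entry replaced by $x_j$. By optimality, $F(\lambda')\le F^*$. Deleting all entries with $|\sqrt{\lambda_i^*}-\sqrt{x_j}|>R$ therefore loses at most $k^2e^{-R^2}F^*\le\delta F^*$.

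*Raise small values.* Replace $\lambda_i^*$ by $\max(\lambda_i^*,\eta)$, and assign it a bin containing the new value. Then $q_i\le\sqrt{\lambda_i^*}\le q_i+1$, so every undeleted entry has $x_j\in W_{q_i}$. By (4) and $k\eta\le\delta$, we now have $\tilde F\ge e^{-\delta}(1-\delta)F^*$.

*Sparsify.* In each occupied bin, apply Lemma 8 to the numbers $\log\lambda_i$. This is allowed by (6).

To bound the loss, expand $\tilde F$ according to the set of columns matched to each bin. A term vanishes unless every column lies in the window of its bin. Every other term is a product, over the bins, of permanents of the form in Lemma 8. So $\tilde F$ is multiplied by at least $e^{-k3^{-d}}\ge e^{-\delta}$.

*Round.* Round each value up to the nearest marked point of its bin, and sort the rows. By (4), this multiplies $\tilde F$ by at least $e^{-\delta}$.

The resulting sequence is sparse, and $e^{-3\delta}(1-\delta)\ge1-4\delta$. ∎

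## 5. The algorithm: proof of Theorem 1

Let $a=(a_1,\dots,a_k)$ be a sparse sequence, with matrix $A$ as in (8).

**The matrix is TP2.** Take $i<i'$ and $j<j'$ with $A_{ij'}A_{i'j}>0$. Since the window endpoints are monotone, $x_j\in W_{q_i}$ and $x_{j'}\in W_{q_{i'}}$. Hence
$$\frac{A_{ij}A_{i'j'}}{A_{ij'}A_{i'j}}=(\lambda_{i'}/\lambda_i)^{x_{j'}-x_j}\ge1.$$

Call $a$ *admissible* if, in addition, $x_i\in W_{q_i}$ for all $i$. By Corollary 6, this is equivalent to $\tilde F(a)>0$. For admissible $a$, every $Z[i,j]$ is positive.

Take the classes to be the sets of rows with a common level. By (7), the nonzero entries of each column lie within
$$w=(d+2)B=O(\Lambda^3)$$
consecutive classes. The same holds in every principal submatrix on an interval. Put
$$t=\lceil\log(2k^4/\delta)\rceil,\qquad L=2+9t\,w^5(\lceil\log_2k\rceil+1)=O(\Lambda^{17}).$$

**The objective is almost a sum of local terms.** Let $s(i)$ be the least index such that $a_{s(i)},\dots,a_i$ contains at most $L$ distinct levels. For admissible $a$, define
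$$\Psi(a)=\sum_{i=1}^k\left(-\lambda_i+\log\frac{Z[s(i),i]}{Z[s(i),i-1]}\right).$$
If every $s(i)$ were replaced by $1$, this sum would telescope to $\log\tilde F(a)$. The change in its $i$th term would be
$$\log\frac{Z[1,i]}{Z[1,i-1]}-\log\frac{Z[s(i),i]}{Z[s(i),i-1]}=\sum_{j=1}^{s(i)-1}\log\frac{Z[j,i]\,Z[j+1,i-1]}{Z[j,i-1]\,Z[j+1,i]}.$$
For $j<s(i)$, the submatrix on $j,\dots,i$ has more than $L$ classes. By Corollary 6, each ratio on the right is within $k^2e^{-t}\le\delta/(2k^2)$ of $1$. Its logarithm therefore has modulus at most $\delta/k^2$. Summing over $i$ and $j$ gives
$$|\Psi(a)-\log\tilde F(a)|\le\delta\quad\text{for every admissible }a.\tag{9}$$

**Dynamic programming.** After choosing $a_1,\dots,a_i$, retain the state
$$(i;\ a_{s(i)},\dots,a_i).$$
It is specified by $i$ and at most $L$ levels with their multiplicities. So there are $\exp(O(L\Lambda))$ states.

The state determines which choices of $a_{i+1}$ are legal. Monotonicity and the window condition are immediate to check. Sparsity can be checked because $L>d+2$. Since $s(i+1)\ge s(i)$, the state and $a_{i+1}$ determine the next state.

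The state also determines the $i$th term of $\Psi$. This term involves two permanents with at most $L$ distinct rows. If the distinct rows are $V_b$, with multiplicities $r_b$, such a permanent equals
$$\Big(\prod_br_b!\Big)\cdot\Big[\prod_bz_b^{r_b}\Big]\ \prod_j\sum_bV_{bj}z_b,$$
where the square brackets denote coefficient extraction. Each partial product has at most $(k+1)^L$ monomials, with rational coefficients of polynomial bit length. Hence each term of $\Psi$ can be computed to additive error $\delta/k$ in time $\exp(O(L\Lambda))$.

Let $\hat\Psi$ be the sum of these computed terms. By (9), $|\hat\Psi-\log\tilde F|\le2\delta$. Maximizing $\hat\Psi$ over admissible sequences is a longest-path problem in the layered graph of states. It takes time
$$\exp(O(L\Lambda))=\exp(O(\Lambda^{18})).$$

**Accuracy.** Let $\hat a$ be a maximizing sequence, with values $\lambda_i$. By Proposition 9,
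$$F(\lambda)\ge\tilde F(\hat a)\ge e^{-4\delta}(1-4\delta)F^*\ge(1-8\delta)F^*.$$
Output $p=\lambda/\sum_i\lambda_i$. By (3),
$$P(p)\ge(1-8\delta)\mathrm{OPT}_k\ge(1-9\delta)\mathrm{OPT}_{k_0}\ge(1-\varepsilon)\mathrm{OPT}_{k_0}.$$

Finally, $e^{\hat\Psi(\hat a)}$ lies between $(1-6\delta)F^*$ and $e^{2\delta}F^*$. Dividing by $(k-m)!\,e^{-n}n^n$ gives $\mathrm{OPT}_{k_0}$ to relative error $\varepsilon$. ∎

## 6. Polynomial time: proof of Theorem 2

The earlier analyses [8, 4, 7] bound the cost of rounding to a geometric grid of ratio $1+\alpha$ by a factor $e^{-O(\alpha n+1)}$. The new observation here is that this cost is quadratic in $\alpha$. An algorithm for the resulting grid problem was given in [7]. We include a short randomized one to keep the proof self-contained.

Take $k=\min(k_0,n^2)$, so that $\mathrm{OPT}_k\ge\mathrm{OPT}_{k_0}/2$ by Lemma 7. For $0<\alpha\le1$, consider the grid $g_a=(1+\alpha)^a/k$, for $a=0,1,\dots$, up to the first point that is at least $n$. It has $J=O(\alpha^{-1}\log n)$ points.

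**Lemma 10.** Some $\lambda$ with all entries on the grid satisfies $F(\lambda)\ge e^{-1-(n+1)\alpha^2/4}F^*$.

*Proof.* Put $e^{\theta_i}=\max(\lambda_i^*,1/k)$. By (4), $F(e^\theta)\ge F^*/e$. Also $\sum_ie^{\theta_i}\le n+1$.

Round each $\theta_i$ randomly to one of the two neighbouring numbers $\log g_a$, preserving its mean. Call the result $\theta_i'$. In the identity
$$\log F(e^\theta)=\log\sum_\sigma\exp\Big(\sum_i\theta_ix_{\sigma(i)}\Big)-\sum_ie^{\theta_i},$$
the first term is convex in $\theta$, so rounding does not decrease its expectation. By Hoeffding's lemma,
$$\mathbb E\,e^{\theta_i'}\le e^{\theta_i+\alpha^2/8}\le(1+\alpha^2/4)e^{\theta_i}.$$
Thus $\mathbb E\log F(e^{\theta'})\ge\log F(e^\theta)-(n+1)\alpha^2/4$, and some outcome is at least this good. ∎

Describe a grid vector by its multiplicities $r=(r_a)$, with $\sum_ar_a=k$, and write $F(r)$ for its value. For a probability vector $z$ on the grid, let $M_z(r)$ be the multinomial probability of $r$ in $k$ draws from $z$. Consider the ordinary mixture likelihood
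$$Q(z)=\prod_{j=1}^k\sum_az_a\,\kappa(g_a,x_j).$$
Expanding the product gives
$$k!\,Q(z)=\sum_rM_z(r)F(r).\tag{10}$$
The vector $r$ is a mode of $M_{r/k}$, so $M_{r/k}(r)\ge(k+1)^{-J}$. Therefore
$$k!\,\max_zQ(z)\ge(k+1)^{-J}\max_rF(r).\tag{11}$$

The algorithm has two steps.

**Step 1.** Find $z$ with $Q(z)\ge\frac16\max Q$.

This takes polynomial time. The function $\log Q$ is concave. Mixing a maximizer with the uniform vector, with weight $1/(2k)$, shows that imposing $z_a\ge1/(2kJ)$ costs at most a factor $2$. On this polytope the partial derivatives of $\log Q$ are at most $2k^2J$. Projected gradient ascent therefore reaches additive error $1$ in polynomially many steps.

**Step 2.** Independently for each $j$, choose a grid point $g_a$ with probability proportional to $z_a\kappa(g_a,x_j)$. Normalize the $k$ chosen values to sum to $1$, and output them.

The chosen values have multiplicity vector $r$ with probability $M_z(r)F(r)/(k!\,Q(z))$, by the expansion that gave (10). Hence, for every $u>0$,
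$$\Pr\big(F(r)<e^{-u}k!\,Q(z)\big)\le e^{-u}\sum_rM_z(r)=e^{-u}.$$

Take $u=2n^{1/3}$. Combining this bound with (3), (11) and Lemma 10 shows that, except with probability $e^{-u}$,
$$\log\frac{\mathrm{OPT}_{k_0}}{P(p)}=O\big(n\alpha^2+\alpha^{-1}\log^2n+n^{1/3}\big).$$
Choosing a rational $\alpha\le1$ of order $n^{-1/3}\log^{2/3}n$ gives the stated ratio.

For finite precision, replace each $\kappa(g_a,x_j)$ throughout by a rational within a factor $e^{\pm1/k}$. This changes every $F(r)$ by a factor of at most $e$. The choice of $u$ leaves room for an exponentially small error in sampling. ∎

## 7. What remains open

The exponent $18$ has not been optimized, and the algorithm of Theorem 1 is not practical as stated. We do not determine whether a constant-factor approximation is possible in polynomial time, or whether computing the exact PML is NP-hard.
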